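\documentclass[11pt]{article}
\usepackage[a4paper,hmargin=0.8in,top=1in,bottom=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\bb}{\mathsf b}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\exc}{exc}

\begin{document}
\begin{center}
{\bf\Large Crystallization of a three-dimensional Lennard--Jones gas\\[1mm] at low temperature}\\[3mm]
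{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
We study identical particles in $\R^3$ interacting through a Lennard--Jones potential with a large exponent and a small hard core. At low positive temperature, for an interval of chemical potentials, we show that every translation-invariant Gibbs measure is a mixture of hexagonal close-packed crystals. In particular, there are periodic Gibbs measures that break both the translational and the rotational symmetry. The model has no reference lattice, and no kind of defect is excluded.
\end{abstract}

\section{Introduction}

\subsection{Motivation and background}

Cold matter forms crystals, although the forces between atoms prefer no position and no direction. Bauerschmidt, Conache, Heydenreich, Merkl and Rolles begin their paper \cite{BCHMR} with the mathematical version of this observation: for a pair potential of Lennard--Jones type in $\R^3$, prove that some infinite volume Gibbs measure at positive temperature has the periodicity of a crystal. See also the review \cite{BL}. We prove this for Lennard--Jones potentials with a large exponent and a hard core.

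At zero temperature, crystallization was established by Theil \cite{Theil} in the plane and by Flatley and Theil \cite{FT} in space, the latter with an additional three-body term. A positive temperature brings three further difficulties. The broken symmetries are continuous, rotation invariance makes the elastic energy non-convex, and dislocations prevent a global numbering of the atoms.

Earlier results remove at least one of these. The models of Merkl and Rolles \cite{MR} and of Heydenreich, Merkl and Rolles \cite{HMR} are rotation invariant, but their atoms are attached to a fixed lattice. So are those in the renormalization group analysis of Adams, Buchholz, Koteck\'y and M\"uller \cite{ABKM}. Aumann \cite{Aumann} admits all defects, with a penalty that grows with the volume. In \cite{BCHMR} and in the work of Giuliani and Theil \cite{GT}, dislocations are present in the thermodynamic limit, but elasticity is linearized. The phonons are then Gaussian, and the method of Fr\"ohlich and Spencer \cite{FS} applies.

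For particles in the continuum, phase transitions are known for special interactions; see \cite{LMP,DR}, the radial pair potential of \cite{OAI}, and the interlocking molecules of \cite{BLRW}. These works do not construct periodic Gibbs measures. In the plane, none are expected for short-range forces \cite{Rich}.

Our proof has two parts. First, we erase isolated defects, one scale after another, by local random maps. Each erasure adds a very small smooth term to the energy. This follows the spirit of Pirogov--Sinai theory \cite{FV}, of Balaban's treatment of large fields \cite{Bal}, and of G\'acs's decomposition of sparse errors \cite{Gacs}.

Second, we must show that large defects are rare. Cutting a dislocated crystal along a slip surface is of no use here: the thermal fluctuations on the two sides do not match, which costs an area, whereas the dislocation pays only for a length. Instead we drive the dislocated crystal and many local copies of a perfect crystal with the same Brownian motions. F\"ollmer's formula \cite{Fo,Lehec} then turns the entropy into a sum of convex one-particle terms, and the error on a ball of radius $r$ is only a small power of $r$. The related Bou\'e--Dupuis formula was brought to field theory by Barashkov and Gubinelli \cite{BG}. Rotations are controlled by the rigidity theorem of Friesecke, James and M\"uller \cite{FJM}, as in \cite{HMR,Aumann}.

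\subsection{The gas and the crystal}

Fix a hard-core diameter $r_c\in(0,0.9]$ and let
\begin{equation}
v(r)=q^{-2}\big(r^{-2q}-2r^{-q}\big)\quad(r\ge r_c),\qquad v(r)=\infty\quad(r<r_c).
\end{equation}
The prefactor only sets the unit of temperature. A finite set $\omega\subset\R^3$ has energy $H(\omega)=\sum_{\{x,x'\}\subset\omega}v(|x-x'|)$. In a bounded domain $\Omega$, the grand canonical measure $P_\Omega$ has density $Z_\Omega^{-1}e^{-\beta(H(\omega)-\mu|\omega|)}$ with respect to $\sum_N dx_1\cdots dx_N/N!$. A \emph{Gibbs measure} is a point process on $\R^3$ satisfying the corresponding DLR equations. Translation-invariant Gibbs measures exist \cite{Ruelle}.

Let $\HH\ni0$ be the hexagonal close packing with nearest-neighbour distance $1$ and horizontal layers. Its symmetry group $\mathbb G$ acts transitively on sites. The translations in $\mathbb G$ form a lattice $\mathbb T$ with two orbits, the \emph{sublattices}, which are exchanged by a point inversion in $\mathbb G$. The stabilizer of a site fixes no non-zero vector, and it commutes only with the matrices $\operatorname{diag}(a,a,a')$. Such a matrix $\Lambda$ is a \emph{stretch} if $|a-1|,|a'-1|\le q^{-2}$. Let $e(\Lambda)$ be the energy per particle of $\Lambda\HH$, and let $e_*$ be its minimum over all stretches.

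The mismatch in a region $X$ between a configuration $\omega$ and a crystal $\cC$ is
\begin{equation}
\mm_X(\omega,\cC)=\sum_{x\in(\omega\cup\cC)\cap X}\min\big\{1,\dist(x,\omega)^2+\dist(x,\cC)^2\big\}.
\end{equation}
It counts displaced, missing and interstitial particles.

\subsection{Model and main result}

Throughout, $c,C>0$ depend only on $r_c$ and may change from line to line. We put $\eps=1.65^{-q}$.

\begin{theorem}[Crystallization]\label{thm}
Let $q$ be large enough, let $0<\mu-e_*\le\eps$, and let $\beta$ be large enough depending on $q$ and $\mu$. There is a stretch $\Lambda$ with the following property. If $\omega$ is distributed according to any translation-invariant Gibbs measure, it can be coupled with a random isometric copy $\cC$ of $\Lambda\HH$ such that:
\begin{enumerate}
\item[(i)] the law of $(\omega,\cC)$ is translation invariant;
\item[(ii)] given $\cC$, the law of $\omega$ is a Gibbs measure, invariant under the translations that preserve $\cC$;
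\item[(iii)] $\E\,\mm_X(\omega,\cC)\le C|X|/\beta$ for every bounded Borel set $X$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Spontaneous breaking of Euclidean symmetry]\label{cor}
For these parameters there is a Gibbs measure that is invariant under all symmetries of $\Lambda\HH$ and satisfies $\E\,\mm_X(\omega,\Lambda\HH)\le C/\beta$ for every unit ball $X$. The group of isometries preserving it is discrete.
\end{corollary}

\paragraph{Discussion of the model.}
The theorem concerns all translation-invariant Gibbs measures, so it also excludes fluid and polycrystalline equilibrium phases. The hexagonal structure is selected by third neighbours, against other stackings whose energy per particle is only exponentially little higher in $q$.

The result has limits. The threshold for $q$ is not explicit, so the potential with $q=6$ is not covered. The hard core may be arbitrarily small, but the threshold depends on it. We treat an interval of low positive pressures, not all large fugacities. We do not prove that the crystalline state is unique up to isometries.

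\paragraph{Organization of the paper.}
Section~\ref{s2} studies the energy near the ground state. Section~\ref{s3} erases defects by means of a cluster expansion, assuming a Peierls estimate. That estimate is proved in Section~\ref{s4}, and the theorem in Section~\ref{s5}. The appendix contains the facts on entropy, rigidity and counting that we need.

Besides $q,\mu,\beta$ there are two small parameters, $\delta_*$ and $\theta$. They are all chosen in the order $\delta_*,\theta,q,\mu,\beta$. We write $\delta=\delta_*/q$ and $\tau=\delta/100$.

\section{The energy near the ground state}\label{s2}

\subsection{Local structure}

Fix a smooth cutoff $\vartheta$ equal to $0$ on $(0,1.68]$ and to $1$ on $[1.7,\infty)$. Put $v_t=\vartheta v$ and $v_s=v-v_t$, and split $H=H_s+H_t$ accordingly.

The kissing number in $\R^3$ is twelve. By compactness there is $\epsilon_0\in(0,0.1)$ such that no point has thirteen others within distance $1+\epsilon_0$ if all distances among the fourteen are at least $1-\epsilon_0$. A \emph{bond} is a pair of particles at distance at most $1+\epsilon_0$. A particle is \emph{broken} unless it has exactly twelve bonds, all of length within $\delta$ of $1$. Its \emph{star} consists of the particles within distance $1.7$.

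\begin{fact}[Hales \cite{Hales}]\label{hales}
A packing of congruent balls in $\R^3$ in which every ball touches twelve others is a stacking of triangular layers, that is, a Barlow packing.
\end{fact}

Fix a large $R_*\ge20$, and call a particle \emph{close-packed} if no broken particle lies within distance $R_*$. By Fact~\ref{hales} and compactness, the particles within distance $10$ of a close-packed one are as close to a Barlow packing as we wish, once $R_*$ is large and $\delta$ is small. A Barlow packing tiles space by regular tetrahedra and octahedra. These are infinitesimally rigid, so the closeness improves to $C\delta$.

A site of a Barlow packing has twelve sites at distance $1$, six at $\sqrt2$, and at most two at $\sqrt{8/3}$. The next distance is $\sqrt3>1.7$. All sites have two at $\sqrt{8/3}$ exactly when the stacking is that of $\HH$. We call a close-packed particle \emph{faulted} if it has fewer than two such partners. A particle is \emph{regular} if no broken or faulted particle lies within distance $2R_*$, and \emph{irregular} otherwise.

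Near a regular particle, the configuration is the image of part of $\HH$ under a labelling $y$. We often identify particles with their labels. Let $N$ be the list of vectors from a site $x$ to the sites of its star, and put $Dy(x)=(y(x+b)-y(x))_{b\in N}$. For a regular particle, $Dy(x)$ lies in the $C\delta$-neighbourhood $\mathcal U$ of $O(3)N$.

Let $e_0=6v(1)+3v(\sqrt2)+v(\sqrt{8/3})$. For a close-packed particle $x$, define
\[
h_x=\sum_{\text{bonds }b\text{ in the star}}\frac{v(|b|)-v(1)}{m(b)}+\frac12\sum_{x'}v(|x-x'|)-3v(\sqrt2)-v(\sqrt{8/3}).
\]
Here $m(b)$ is the number of stars containing $b$, and $x'$ runs over the other particles of the star that are not bonded to $x$.

\begin{lemma}[Peierls condition at zero temperature]\label{zero}
For regular $x$ we have $h_x=h(Dy(x))$, where $h$ is smooth and $O(3)$-invariant on $\mathcal U$, with $h(N)=0$, $|h'(N)|\le\sqrt\eps$ and $h\ge-\eps$. Near $N$, the Hessian $h''$ is within $C\delta_*$ of a fixed non-negative form whose kernel consists of the infinitesimal rotations. Moreover,
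\begin{equation}\label{peierls0}
H_s(\omega)-e_0|\omega|=\sum_{x\text{ regular}}h_x+D(\omega),\qquad D(\omega)\ge1.64^{-q}\,\#\{\text{irregular particles}\}.
\end{equation}
The term $D$ is a sum of local contributions from the neighbourhoods of irregular particles. The bound holds separately for groups of them that are far apart.
\end{lemma}

\begin{proof}
We have $v'(1)=0$, and $v''=2+O(\delta_*)$ within $C\delta$ of $1$. Each star of a Barlow packing is the vertex set of a face-connected family of tetrahedra and octahedra. So the bond part of $h_x$ is at least $c$ times the squared distance of the star from an ideal one. The remaining pair terms have derivatives $O(2^{-q/2})$. This gives the claims on $h$. It also gives $h_x\ge-C2^{-q}$ for all close-packed $x$, and $h_x\ge cq^{-2}(8/3)^{-q/2}$ for faulted $x$.

Now subtract $\sum_{\text{close-packed}}h_x$ from $H_s-e_0|\omega|$. Three kinds of terms are left: the unused shares of the non-negative bond energies $v-v(1)$; the terms $q^{-2}(12-\deg x)/2$; and a remainder of at least $-Cq^{-2}(1+\epsilon_0)^{-q}$ for each particle that is not close-packed. A bond whose length deviates by more than $\delta$ lies in no close-packed star, and it contributes at least $cq^{-2}\delta_*^2$. A particle of degree above twelve is near a bond shorter than $1-\epsilon_0$, which contributes at least $q^{-2}(1-\epsilon_0)^{-q}$.

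By the hard core, the total is at least $cq^{-2}\delta_*^2$ times the number of broken particles. Each irregular particle is within $2R_*$ of a broken or faulted one, and $\sqrt{8/3}<1.64$. This proves \eqref{peierls0}.
\end{proof}

For regular $x$, let $\vol_x$ be a quarter of the volume of the adjacent tetrahedra plus a sixth of the volume of the adjacent octahedra. These polyhedra have disjoint interiors. So if $\omega$ lies in a convex domain of volume $\Vol$, then $\cV=\Vol-\sum_x\vol_x$ is at least the volume they leave uncovered.

For $0\le P\le2\eps$, the enthalpy $\hat h=h+P\vol$ has a $C$-Lipschitz derivative on $\mathcal U$. For $F,F^*\in\mathcal U$ of the same orientation,
\begin{equation}\label{breg}
\hat h(F)-\hat h(F^*)-\hat h'(F^*)(F-F^*)\ge c\dist(F,SO(3)F^*)^2-C\delta|F-F^*|^2 .
\end{equation}
To see this, write $F=OF'$ with $O\in SO(3)$ and $F'$ closest to $F^*$. Taylor's formula gives the inequality for $F'$ without the last term. By invariance, $\hat h'(F^*)$ annihilates the infinitesimal rotations of $F^*$. Hence $|\hat h'(F^*)(F-F')|\le C|\hat h'(F^*)||F-F^*|^2$, and $|\hat h'|\le C\delta$ on $\mathcal U$.

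\subsection{Charts}

\begin{lemma}[Charts]\label{charts}
Consider a large ball or thick spherical shell without irregular particles. Up to a boundary layer of bounded width, it is either empty or tiled by the polyhedra of regular particles. In the latter case the local labellings glue to a map from its particles to $\HH$. For a ball $B(x,d)$ with $x\in\omega$, this map has a $(1+C\delta)$-bi-Lipschitz inverse $y$ on $\HH\cap B(0,d/2)$, with $y(0)=x$.
\end{lemma}

\begin{proof}
The union of the polyhedra is open and closed in the region. Labellings near adjacent particles differ by a unique element of $\mathbb G$, and the region is simply connected, so they glue. The piecewise affine extension is locally $(1+C\delta)$-bi-Lipschitz. Lifting rays from $0$ gives $y$. Each of the two maps is $(1+C\delta)$-Lipschitz because its domain is convex.
\end{proof}

\section{Cluster expansion}\label{s3}

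\subsection{Scales and marks}

Define $\gamma$ by $10^{6\gamma}=1+\theta^2$, and put
\[
\kappa=\gamma/100,\qquad p_0=1.64^{-q}\beta,\qquad R_k=10^{6k}p_0^{1/\gamma},\qquad p_k=R_k^\gamma .
\]
Then $\beta\le R_0^{2\gamma}$, and $e^{-p_k}$ is smaller than any fixed power of $R_k^{-1}$. At scale $r$ we use the two shorter lengths
\[
\rho(r)=r^{1-\kappa},\qquad \ell(r)=r^{1-\kappa/2},
\]
and we write $\ell_k=\ell(R_k)$, $\ell_{-1}=1$. At scale $r$, a bar, as in $\bar y(z)$, denotes the average over labels within $\rho(r)$ of $z$. Averaging reproduces affine maps.

Fix a top level $K$, an integer $n\approx R_K^{100}$, and a parallelepiped $\Omega$ of size about $n$, to be specified in Section~\ref{s5}. All estimates are uniform in $K$.

The condition that a particle be regular is not convex. We replace it by conditions that are both convex and rotation invariant. Let $F_j(x)$ be the linear part of the least-squares affine fit to $y$ on the labels within $\ell_j$ of $x$. We measure matrices by $|F|=|FN|$. With $\tau_j=\tau/(100(j+1)^2)$, put
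\[
A_0(x)=\frac{Dy(x)-F_0(x)N}{\tau_0},\qquad A_j(x)=\frac{F_{j-1}(x)-F_j(x)}{\tau_j}.
\]
These are linear in $y$ and vanish on affine maps. By the Poincar\'e inequality,
\begin{equation}\label{Aj}
|A_j(x)|^2\le C\tau_j^{-2}\ell_{j-1}^{-3}\sum_{|z-x|\le\ell_j}|Dy(z)|^2 .
\end{equation}

Fix a smooth convex function $\bb$ on $[0,1)$ that vanishes on $[0,\frac12]$ and equals $\exp(1/(1-t))$ near $t=1$. Put $\bb=\infty$ on $[1,\infty)$. Note that $\bb'+\bb''\le C(1+\bb)^2$. We call $\bb_j(x)=\bb(|A_j(x)|)$ the \emph{barrier} of level $j$.

Given $\omega$, each particle with no irregular particle within $R_j/100$ receives a \emph{mark} of level $j$ with probability $1-e^{-\beta\bb_j(x)}$, independently. Let $\mathcal B_k(\omega,M)$ be the probability of a given set $M$ of marks of levels $0,\dots,k$. Marks and irregular particles are the \emph{defects}; irregular particles have level $-1$. A \emph{$k$-cluster} is a connected component of the defects of level at most $k$, where two defects are linked if their distance is at most $200R_k$.

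\subsection{Effective weights}

Put $\lambda_{-1}=4$ and $\lambda_j=300R_j$. A \emph{potential of level $j$} is a function $\varphi(T;\omega,M)$ of a finite tuple $T$ of points of $\R^3$, the \emph{anchors}, and of a marked configuration. We require the following.
\begin{itemize}
\item It is invariant under isometries. It depends only on the particles, and the marks of level at most $j$, within $\lambda_j$ of $T$. It vanishes unless some particle lies within distance $1$ of the first anchor.
\item It is $C^2$ in the positions of the particles farther than $2\lambda_j$ from all defects of level at most $j$, as long as the set of defects does not change.
\end{itemize}
Let $\|\varphi(T)\|$ be the supremum over configurations of $|\varphi|+\sum|\partial\varphi|+\frac12\sum|\partial^2\varphi|$, with derivatives in those positions. This norm is submultiplicative. Set
\[
\|\varphi\|=\sup_x\int e^{(1+2^{-j})|T|}(1+\diam T)^{100}\,\|\varphi(T)\|\sum_{x'\in T}\delta_x(x')\,dT ,
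\]
where the integral includes a sum over the length $|T|$. Smearing both particles of each pair with a smooth radial probability density on the unit ball gives $\beta H_t=\int\varphi_{-1}(T)\,dT$, with $\|\varphi_{-1}\|\le\beta q^{-10}\eps$.

We shall construct a Markov chain $(\omega_k,M_k)_{k\le K}$ with $\omega_0\sim P_\Omega$, such that $(\omega_k,M_k)$ has density $W_k/Z_\Omega$, where
\begin{equation}\label{Wk}
W_k=e^{-\beta(H_s-\mu|\omega|)}\,\mathcal B_k\;\prod_{j<k}\ \prod_{j\text{-clusters }\Gamma}s_j(\Gamma)\;\exp\Big(-\sum_{j=-1}^{k-1}\int\varphi_j(T)\,dT\Big).
\end{equation}
Here $s_j(\Gamma)\in[0,1]$ depends on the configuration within $50R_j$ of $\Gamma$, and $\varphi_j$ is a potential of level $j$ with
\begin{equation}\label{phij}
\|\varphi_j\|\le e^{-p_j/2}\qquad(j\ge0).
\end{equation}
For $k=0$ we only add the marks of level $0$. For the rest of this section, assume \eqref{Wk} and \eqref{phij} at level $k$.

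It is convenient to regroup the potentials. Distribute each $T$ among the particles $x$ within distance $2$ of its first anchor, using a smooth invariant partition of unity. For dyadic $\ell\ge4$, collect the terms with $\max(\diam T,\lambda_j)\in(\ell/2,\ell]$. The last exponent in \eqref{Wk} becomes $-\sum_{x,\ell}\Psi_{x,\ell}$, where
\begin{equation}\label{Psi}
\|\Psi_{x,\ell}\|\le C\beta q^{-10}\eps\,\ell^{-100}.
\end{equation}
If $B(x,5\ell)$ contains no defect of a level $j$ with $\lambda_j\le\ell$, then $\Psi_{x,\ell}$ is a fixed invariant $C^2$ function of the labelled field. We call it the \emph{clean value}.

Let $Y$ be a field whose stars are all within $\tau$ of one rigid star, let $y$ be a field of regular particles, and put $w=y-Y$. The clean value satisfies
\begin{equation}\label{PsiTaylor}
\begin{aligned}
|\Psi(y)-\Psi(Y)-\Psi'(Y)w|&\le\beta\eps\ell^{-90}\textstyle\sum|Dw|^2,\\
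|\Psi'(y)-\Psi'(Y)|&\le\beta\eps\ell^{-90}\big(\textstyle\sum|Dw|^2\big)^{1/2},
\end{aligned}
\end{equation}
with sums over labels within $10\ell$ of $x$. Indeed, if $|Dw|\le\tau$ there, the segment from $Y$ to $y$ consists of regular configurations, and we use the second derivative. Otherwise $\sum|Dw|^2\ge\tau^2$, and the bounds on $\Psi$ and $\Psi'$ suffice.

\subsection{The perfect crystal}

On the torus $\HH/n\mathbb T$, consider fields $Y(z)=\Lambda z+u(z)$ with $u$ periodic and $\Lambda$ a stretch. Add a last barrier, with $A_{K+1}=(F_K-\Lambda)/\tau_{K+1}$. When all barriers are finite, $|DY-\Lambda N|\le\tau$, so $Y$ describes a configuration of regular particles. Define
\begin{equation}\label{Gx}
G_x=\beta(h_x+P\vol_x+e_0-\mu)+\beta\sum_{j\le K+1}\bb_j(x)+\sum_{\ell\le n/100}\Psi_{x,\ell},\qquad
\cH=\sum_xG_x+\frac\beta{2n}\sum_x|u(x)|^2 .
\end{equation}
The sum of the $\vol_x$ does not depend on $u$. Let $P_k$ be the value of $P$ for which $\max_\Lambda\int e^{-\cH}du=1$, and let $\Lambda_k$ be the maximizer. The \emph{reference measure} of level $k$ is $e^{-\cH}du$ for these values. We write $S(x,z)=\partial G_x/\partial Y(z)$.

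\begin{lemma}[The reference measure]\label{ref}
\leavevmode
\begin{enumerate}
\item[(a)] $\mu-e_*\le P_k\le2\eps$, $|\Lambda_k-I|\le C\sqrt\eps$, and $|\Lambda_k-\Lambda_j|\le e^{-p_j/5}$ for $j\le k$.
\item[(b)] $\E u=0$. The average of $u$ over a ball or box of size $\rho\ge1$ is sub-Gaussian with variance at most $C/(\beta\rho)$.
\item[(c)] $\E\big[e^{\beta\bb_j};\,|A_j|\ge\frac14\big]\le e^{-p_j}$.
\item[(d)] If the last barrier is left out of $S$, then $\sum_x\E S(x,z)\otimes(x-z)=0$ for every $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{zero}, \eqref{Psi} and Korn's inequality, $\cH$ is jointly convex in $(\Lambda,u)$ on the convex set where it is finite. Its Hessian in a direction $w$ is at least $c\beta\sum|Dw|^2$, plus the mass term. By the Pr\'ekopa and Brascamp--Lieb inequalities \cite{BrL}, the free energy per site is $c\beta$-convex in $\Lambda$, and linear functionals of $u$ are sub-Gaussian with the variances of the comparison Gaussian. The site symmetry gives $\E u=0$. This proves (b).

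The site symmetry also makes $u=0$ the minimizer of $\cH$ without the potentials $\varphi_j$, $j\ge0$. So the free energy per site is $\beta(e(\Lambda)-\mu+P\det\Lambda/\sqrt2)+O(\log\beta)$. This gives the first two claims of (a). Passing from level $j$ to level $j+1$ changes it by at most $Ce^{-p_j/2}$, and strong convexity gives the third.

The matrix in (d) commutes with the site stabilizer and is the same at all sites. Its two independent entries are proportional to the derivatives of the free energy in $\Lambda$, which vanish.

For (c), \eqref{Aj} gives $\mathbb P(|A_j|\ge\frac14)\le C\exp(-c\beta\tau_j^2\ell_{j-1}^3)$. On its range, $A=A_j(x)$ has a centred density $f=e^{-\beta\bb}g$, where $g$ is log-concave and supported in the unit ball. Fradelizi's inequality \cite{Frad} states that $\sup f\le e^{\dim}f(0)$ for a centred log-concave density. Since $f=g$ on $\{|A|\le\frac12\}$, we get $g(A)\le f(A/2)^2/f(0)\le Cf(A/2)$. Integrating over $|A|\ge\frac12$ proves (c).
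\end{proof}

A \emph{placement} of level $k$ is a map $\phi(z)=O\Lambda_kz+t$ with $O\in O(3)$.

\subsection{Erasing isolated defects}

Write $R=R_k$, $p=p_k$ and $\rho=\rho(R)$. For a particle $x$ with no irregular particle within $R/2$, put
\begin{equation}\label{rough}
\mathcal R_k(x)=\min_\phi\ \beta R^{-2}\sum_{|z-x|\le10^{-4}R}|\bar y(z)-\phi(z)|^2+\beta\sum_{j\le k}\bb_j(x).
\end{equation}
Call $x$ \emph{rough} if $\mathcal R_k(x)\ge\theta p$. Suppose that $\mathcal R_k(x)\le3\theta p$. Since $\bar y$ is Lipschitz, $|\bar y-\phi|\le R^{1/2}$ on this ball. Hence $|y-\phi|\le C\rho$ and $|F_k(x)-O\Lambda_k|\le CR^{-\kappa/2}$, and the barriers give $|Dy(x)-O\Lambda_kN|\le\tau$. In this range $\mathcal R_k$ is smooth, with derivatives at most $R^C$.

The terms $\Psi_{x,\ell}$ with $\ell>R/100$ are called \emph{far}. The \emph{near weight} is $W_k$ without them. A $k$-cluster of diameter greater than $R$ survives. Every other $k$-cluster $\Gamma$ is treated independently, as follows.
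\begin{enumerate}
\item[(E1)] Pick $x_0\in\Gamma$ uniformly. The cluster survives if the shell $3R\le|x-x_0|\le20R$ is empty or contains a rough particle.
\item[(E2)] Otherwise, apply Lemma~\ref{charts} and chain boundedly many of the balls in \eqref{rough}. This gives a labelling of the shell on $4R\le|z|\le19R$ and one placement $\phi$ with
\begin{equation}\label{shell}
\beta R^{-2}\sum|\bar y-\phi|^2\le C\theta p,\qquad |y-\phi|\le C\rho,\qquad|\phi(0)-x_0|\le1 .
\end{equation}
The labelling is injective, since it is injective locally and close to $\phi$. Choose uniformly among such labellings. The \emph{cell} is the region enclosed by the particles with $|z|\ge10R$. Remove its particles and marks, and \emph{refill} it with an unmarked field on $|z|<10R$. The new field is sampled proportionally to the near weight, under the following condition: for some $O\in O(3)$ and all $|z|\le15R$,
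\begin{equation}\label{fill}
\beta\bb_j(z)\le R\quad(j\le k),\qquad|F_k(z)-O\Lambda_k|\le\tau/2 .
\end{equation}
Such a field consists of regular particles.
\item[(E3)] Accept with probability $\prod_{15R\le|z|\le35R}\vartheta_0(\mathcal R_k(z)/\theta p)$, where $\vartheta_0$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On rejection, restore the old content; the cluster survives.
\item[(E4)] On acceptance, move each particle with $|z|\le30R$ by an independent vector with a smooth radial density supported in $B(0,R^{-10})$.
\end{enumerate}
Finally, add the marks of level $k+1$. Let $s_k(\Gamma)$ be the probability that $\Gamma$ survives. Different clusters involve disjoint regions, and all changes occur well inside $\Omega$.

Fix the labelled particles outside a cell. Let $Z^{\rm def}$ be the total near weight of the marked contents for which (E1) and (E2) can produce this cell. Let $Z^{\rm fill}$ be the total near weight of the fields satisfying \eqref{fill}. The following estimate is proved in Section~\ref{s4}, using only \eqref{Wk} and \eqref{phij} at level $k$.

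\begin{proposition}[Peierls estimate]\label{peierls}
$Z^{\rm def}\le e^{-0.95p}Z^{\rm fill}$.
\end{proposition}

\begin{lemma}[One step]\label{step}
Formulas \eqref{Wk} and \eqref{phij} hold at level $k+1$. The number $\mathsf n_k$ of erased clusters satisfies $\E e^{\mathsf n_k}\le\exp(e^{-p/2}|\Omega|)$.
\end{lemma}

\begin{proof}
Let $\sigma$ record one erasure: the old marked particles, the choices made, and the field on $|z|\le30R$ just before (E4). Its anchor is $y(0)$. The outcome $(\omega,M)$ and a family $\boldsymbol\sigma$ of such records determine the previous state $\omega^{\boldsymbol\sigma}$. Before the new marks are added, the outcome therefore has weight $W_k\prod_\Gamma s_k(\Gamma)\,\Xi$, where
\[
\Xi=\int d\boldsymbol\sigma\;1_{\rm iso}(\boldsymbol\sigma)\prod_{\sigma\in\boldsymbol\sigma}\mathsf w(\sigma)\,
\exp\Big(-\sum_{j<k}\int_{\rm far}\big[\varphi_j(T;\omega^{\boldsymbol\sigma})-\varphi_j(T;\omega)\big]dT\Big).
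\]
The indicator says that the erased clusters are mutually isolated. The weight $\mathsf w(\sigma)$ is the product of:
\begin{itemize}
\item the near weight of the old content divided by $Z^{\rm fill}$, and the probabilities of the choices;
\item the acceptance probability in (E3) and the density of the displacements in (E4);
\item the ratio of the near weights before and after (E4);
\item the indicator that the old cluster is isolated from the defects of $\omega$.
\end{itemize}
The first item depends on $\sigma$ alone. The second is smooth in $\omega$. On the support of these two, the barriers involved are at most $R$ and all stars are within $2\tau$ of rigid ones. So the third is at most $2$ and has derivatives at most $R^C$. By Proposition~\ref{peierls}, the integral of $\mathsf w$ and of its first two derivatives over records with a given anchor is at most $R^Ce^{-0.95p}$.

The far terms have total norm at most $C\beta R^{-100}$ if the diameter factor is dropped, and at most $\beta$ with it. One record thus changes the far energy by at most $1$, and deleting a record preserves $1_{\rm iso}$. So the correlation functions of the records are at most $e^{-0.9p}$ per record. This gives the bound on $\mathsf n_k$.

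Now expand the exponential in its power series. We obtain collections of two kinds of objects, records and tuples. Two records are adjacent if their anchors are within $300R$. A record and a tuple are adjacent if they have anchors within $50R$. The bracket belonging to $T$ depends only on the adjacent records, and vanishes if there are none. Hence $\Xi$ is the partition function of a hard-core gas whose polymers are the connected collections.

We apply the cluster expansion on a general measure space \cite{PU}. Define $-\varphi_k(T)$ as the contribution to $\log\Xi$ of the clusters with anchor list $T$, listing first the anchor of a record. Adjacency does not depend on $\omega$. Therefore $\varphi_k$ inherits the invariance, locality and smoothness required at level $k$.

By the tree-graph inequality, $\|\varphi_k\|$ is bounded by a sum over trees of adjacent objects. Give each object an extra factor $2$, each anchor a factor $e^{1+2^{-k}}$, and each record a factor $e^{0.6p}$. To sum the leaves, reserve a further factor $e$ for each record and $e^{2^{-k}|T|}$ for each tuple. The latter is available because the old potentials have exponent at least $1+2^{-k+1}$. The objects adjacent to a record then have total weight at most $CR^3(\beta R^{-100}+e^{-p/4})\le1$. Those adjacent to a tuple have total weight at most $C|T|R^3e^{-p/4}\le2^{-k}|T|$. So the tree sum converges.

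For a cluster of $m$ objects, the diameter factor is at most $R^C2^m$ times the largest diameter factor among its tuples. The $2^m$ has been reserved, and distinguishing one tuple costs $R^C$. Every cluster contains a record, so $\|\varphi_k\|\le R^Ce^{-0.6p}$.
\end{proof}

\subsection{The cost of surviving}

An \emph{atom} is one of the following objects, each with a value and a ball:
\begin{itemize}
\item an irregular particle, of value $p_0$ and radius $0$;
\item a mark of level $j$, of value $p_j$ and radius $2\ell_j$;
\item a particle that is rough at level $j$ and has no mark of level at most $j$, of value $\theta^2p_j$ and radius $R_j/2000$;
\item an empty ball of radius $R_j$ in $\Omega$, of value $p_j$.
\end{itemize}
An atom of level $j$ must lie within $R_{j+1}$ of a defect of level at most $j$. A \emph{witness} is a set of atoms with disjoint balls. Its value is the sum of their values.

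\begin{lemma}[Witnesses]\label{witness}
If $W_k>0$ and $0\le j\le k$, then every defect $x$ of level at most $j$ has a witness of value at least $p_j$ inside $B(x,R_j/10)$.
\end{lemma}

\begin{proof}
Irregular particles for $j=0$, and marks of level $j$, are their own witnesses. To pass from $j$ to $j+1$, let $\Gamma$ be the $j$-cluster of $x$. If $\diam\Gamma>R_j$, then $\Gamma$ contains $x'$ with $R_j/2<|x-x'|\le201R_j$, and we join the two witnesses. Otherwise $s_j(\Gamma)>0$. So there is an empty ball or a rough particle at distance between $2R_j$ and $50R_j$ from $x$, and we add it. In both cases the value is at least $(1+\theta^2)p_j=p_{j+1}$.
\end{proof}

\section{Comparison with the perfect crystal}\label{s4}

We treat two situations together. In the \emph{cell}, we consider the contents counted in $Z^{\rm def}$, with their near weight, and put $\mathfrak t=1$. In the \emph{box}, $k=K$, we consider all states with weight $W_K$, and put $\mathfrak t=|\Omega|/R_K^3$. As before $R=R_k$ and $p=p_k$, and we write $P=P_k$.

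\subsection{Skeletons}

Let $r_*=q^{1000/\kappa}$. Let $d(x)$ be the minimum of $R$ and the distance from $x$ to the irregular particles. Particles with $d<100r_*$ are \emph{core particles}. Among the others, choose a maximal family of centres $x_i$, $i\ge1$, with radii $r_i=\lfloor d(x_i)/100\rfloor$ and $|x_i-x_j|\ge\min(r_i,r_j)/10$. In the cell, particles with labels $|z|>6R$ are not used as centres.

\emph{Chart $i$} is the ball of labels of radius $2r_i$ around $x_i$. Its \emph{inner part} is the ball of radius $r_i/4$. The charts have bounded overlap. Overlapping charts have comparable radii and lie in one larger chart. In the cell we add chart $0$, the shell $4R\le|z|<10R$, with $r_0=R$ and inner part $6R\le|z|\le6.5R$.

Fix a smooth increasing $f$ that vanishes on $(-\infty,0]$, equals $e^{-1/t}$ near $0^+$, and equals $1$ on $[1,\infty)$. Fix a smooth $\Theta(t)\ge\max(t,\frac12)$ with $\Theta(t)=t$ for $t\ge1$. Put
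\[
\psi_i=f(2-2|z|/r_i),\qquad\psi_0=f(2|z|/R-10)\,f(8-|z|/R),\qquad\chi_i=\psi_i\Big/\Theta\Big(\sum\nolimits_j\psi_j\Big).
\]
Then $1-\sum_i\chi_i=\chi_{\rm core}+\chi_{\rm out}$. The first function lives on core particles. The second occurs only in the cell, on $|z|\ge7R$, where $\chi_0+\chi_{\rm out}=1$.

In a chart of radius $r$, put $L=r^{\kappa/20}$. Since $r\ge r_*$, this dominates the powers of $q$ and $\log r$ that occur below. Call a site \emph{essential} if $\chi\ge\eps r^{-20}$ there. Within distance $10\ell(r)$ of an essential site, $\chi$ varies by at most a factor $2$, and
\begin{equation}\label{chi}
|\nabla^l\chi|\le r^{-l}\min(L\chi,C\sqrt\chi)\qquad(l=1,2,3).
\end{equation}
Within that distance of any other site, $\chi\le2\eps r^{-20}$. An error is \emph{negligible} if it is $O(\beta\eps r^{-10})$ per chart. Non-essential sites contribute negligibly to all sums below.

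For a placement $\phi$ with the orientation of the chart, let $\exc(\phi)$ be the amount by which $\sum_{\rm inner}|\bar y-\phi|^2$ exceeds its minimum over such placements. The \emph{skeleton} of a state consists of the following data.
\begin{enumerate}
\item[(S1)] The positions of the core particles and centres, rounded to a grid of mesh $r_c/2$; which core particles are irregular; the radii; the transition maps between charts; and the labels of core particles in charts. These data determine an index set for all particles.
\item[(S2)] For each chart, to precision $(\beta r_i)^{-10}$: a minimizing placement $\phi_i$, and the averages of $y$ over a fixed partition into boxes of size $\rho(r_i)$.
\item[(S3)] For $0\le j\le k$, the indices of a maximal $R_j$-separated set of defects of level at most $j$. Let $N_j$ be its size, and let $N_{-1}$ be the number of irregular particles. We also record a witness of value
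\begin{equation}\label{V}
V\ge\max\big(p_0N_{-1},\ p_0N_0,\ \dots,\ p_kN_k\big).
\end{equation}
Of its empty balls, only the number at each level is recorded.
\end{enumerate}
The witness exists by Lemma~\ref{witness}. In the cell, $p\le V\le R^5$. Charts with $r_i<R_0$ number at most $CN_{-1}$ per dyadic scale. Those with $R_j\le r_i<R_{j+1}$ number at most $CN_j$, apart from $C\mathfrak t$ charts of radius comparable to $R$. Appendix~\ref{acount} proves the following.

\begin{lemma}[Counting]\label{count}
There are at most $\exp(t/100+CR^{4\kappa}\mathfrak t)$ skeletons with $V\le t$.
\end{lemma}

Fix a skeleton $s$. Its states are described by the indexed positions $y$ and the marks. Let $W^s(y)$ be their weight, summed over the marks. For a law $\nu$ of $y$ with bounded density, supported in $\{W^s>0\}$, put
\[
\mathcal F(\nu)=-\E_\nu\log W^s-\Ent(\nu),
\]
where $\Ent$ is the differential entropy.

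Using Appendix~\ref{afoll}, we realize $\nu$ as a field $y$ driven by Brownian motions $\xi_x$, one for each particle, with $-\Ent(\nu)=\sum_xI_x(y)$. For each chart, let $Y^i=\phi_i+u^i$ be the optimally driven reference field of level $k$, rotated to match $\phi_i$. It uses the motions $\xi_x$ at the labels of chart $i$, and fresh independent motions at all other sites of the torus. Put
\[
w^i=y-Y^i,\qquad\Gamma_i=\beta\sum_x\chi_i(x)\,\E\big(|Dw^i(x)|^2+r_i^{-2}|w^i(x)|^2\big).
\]

\subsection{One chart}

We drop the index $i$. In a chart of radius $r$, we \emph{retain} in $G_x$ and $S(x,z)$ only the star term, the barriers with $\ell_j\le\ell(r)$, and the clean $\Psi_{x,\ell}$ with $\ell\le\ell(r)$. By \eqref{Psi} and Lemma~\ref{ref}(c), the omitted terms of the reference field, the mass term, and their derivatives are negligible. Since $\int e^{-\cH}du=1$, transitivity shows that $\E G_x(Y)+I_x(Y)$ vanishes up to such terms. Write $\tilde S=S(Y)-\E S(Y)$.

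\begin{lemma}[One chart]\label{one}
Let $y$ be a driven field of regular particles on the chart, with $\beta r^{-2}\E\exc(\phi)\le Cr^\kappa$, and let $w=y-Y$. Then
\[
\sum_x\chi(x)\big(\E G_x(y)+I_x(y)\big)\ge J+c\Gamma-C(r^\kappa+\beta\eps/r),\qquad
J=\sum_{x,z}(\chi(x)-\chi(z))\,\E[\tilde S(x,z)\cdot w(z)].
\]
Deleting one barrier of level $j$ from the left side lowers the bound by at most $e^{-p_j/3}$.
\end{lemma}

\begin{proof}
Expand each term of $G_x(y)$ around $Y$. The barriers are convex. For the other terms use \eqref{breg} and \eqref{PsiTaylor}. By the rigidity estimate in Lemma~\ref{rigid} and by Lemma~\ref{ref}(b), the remainders, weighted by $\chi$, sum in expectation to at least $c\Gamma-Cr^\kappa$, up to negligible errors. If a barrier is deleted, its value and its linear term at $Y$ are at most $e^{-p_j/3}$ in expectation, by Lemma~\ref{ref}(c).

For the entropy we use \eqref{subgrad}, which gives $I_z(y)\ge I_z(Y)-\sum_x\E[S(x,z)\cdot w(z)]$ up to negligible errors. The linear terms therefore add up to $J$ with $S$ in place of $\tilde S$.

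It remains to bound the contribution of the mean $\E S$. We have $\sum_x|\E S(x,z)|\,|x-z|^3\le C\beta\sqrt\eps$, by Lemmas~\ref{zero} and~\ref{ref}. Expand $\sum_x(\chi(x)-\chi(z))\E S(x,z)$ in Taylor series at $z$. The first-order term is negligible by Lemma~\ref{ref}(d). By inversion symmetry, the second-order coefficient has opposite signs on the two sublattices. After pairing adjacent sites, this term acts on $Dw$ or produces a third derivative of $\chi$. By \eqref{chi}, the total is at most
\begin{equation}\label{mean}
C\beta\sqrt\eps\,r^{-2}\sum_z\sqrt{\chi(z)}\;\E\big(|Dw(z)|+|w(z)|/r\big)\le C(\beta\eps\Gamma/r)^{1/2}.
\end{equation}
This is absorbed by $c\Gamma+C\beta\eps/r$.
\end{proof}

We need two more estimates. For a weight $\psi$, write $\|g\|_\psi^2=\sum\psi\,\E|g|^2$, with the sum over the essential sites and their $10\ell(r)$-neighbourhoods. The box averages of $y$ are fixed by the skeleton, and those of $u$ have variance at most $C/(\beta\rho)$. So the Poincar\'e inequality on boxes gives
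\begin{equation}\label{fluct}
\beta\|w-\E w\|_\chi^2\le C\rho^2\Gamma+Cr^3/\rho .
\end{equation}
This also holds if $y$ is itself a reference field.

Next, let $Y,Y'$ be two reference fields, with kernels $S,S'$. By Lemma~\ref{ref}(c), outside an event whose contribution is negligible, all their barriers in the chart are at most $r^{\kappa/100}$. The barrier Hessians then sum to at most $\beta L$. Also $\sum_z|\partial F_j(x)/\partial y(z)|\,|z-x|\le C$. Together with \eqref{PsiTaylor}, this gives, for weights $\psi$ that vary by a bounded factor over distance $10\ell(r)$,
\begin{equation}\label{lip}
\sum_{x,z}\psi(x)\,|x-z|\;\E\big[|(S-S')(x,z)|\,|g(z)|\big]\le C\beta L\,\|D(Y-Y')\|_\psi\,\|g\|_\psi
\end{equation}
up to a negligible error, whenever $\E|g|^2\le Cr^2$.

\begin{lemma}[Locality of the reference field]\label{local}
Suppose that $Y,Y'$ have the same placement and that their Brownian motions agree on a chart of radius $r$. Then $w=Y'-Y$ satisfies $\Gamma\le C(r^{2\kappa}+\beta\eps/r)$.
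\end{lemma}

\begin{proof}
Apply Lemma~\ref{one} to $y=Y'$, then with the roles exchanged, and add. The left sides are negligible. The two terms $J$ add up to $\sum(\chi(x)-\chi(z))\E[(\tilde S-\tilde S')\cdot w]$. By \eqref{chi}, \eqref{lip} and \eqref{fluct}, this is at most
\begin{equation}\label{T1}
CL^2r^{-1}\,\Gamma^{1/2}(\rho^2\Gamma+r^3/\rho)^{1/2}\le r^{-\kappa/2}\Gamma+r^{2\kappa}
\end{equation}
in absolute value.
\end{proof}

\subsection{All charts}

In the box, put $\Vol=|\Omega|$ and $\mathcal O=0$. In the cell, let $\Vol=\sum_{|z|\le11R}\vol_z$, computed for any refill; it depends only on the exterior. Put $\chi=1-\chi_{\rm out}$ and
\[
\mathcal O=\sum_{|x|\le11R}\chi_{\rm out}(x)\big(\E G_x(y)+I_x(y)\big)+\sum_{x,z}(\chi(x)-\chi(z))\,\E[\tilde S^0(x,z)\cdot w^0(z)],
\]
with $I_x=0$ at the fixed particles. The weights in the cell are normalized to include the terms centred at labels up to $11R$. Chart $0$ retains exactly the barriers of levels at most $k$.

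\begin{proposition}[Comparison]\label{comp}
For every skeleton and every $\nu$ as above,
\[
\mathcal F(\nu)+\beta P\Vol\ \ge\ \mathcal O+0.99\,V+c\sum_i\Gamma_i+\tfrac12\beta P\,\E\cV-CR^{3\kappa}\mathfrak t .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: removing the marks.}
Call a barrier \emph{secured} if, in every state with skeleton $s$, its factor $e^{-\beta\bb_j(x)}$ occurs in $\mathcal B_k$. All but $CR_j^3N_j$ barriers of level $j$ are secured; see Appendix~\ref{acount}. So are the barriers in the shell, and those in \eqref{rough} at rough atoms. The remaining factors of $\mathcal B_k$ sum over the marks to at most $1$, and $s_j\le1$.

Replace each retained $\Psi_{x,\ell}$ by its clean value, and drop the others. By \eqref{Psi}, this costs at most $C\beta\eps r_*^3N_{-1}+\sum_{j\ge0}N_j$, plus negligible errors.

Now insert \eqref{peierls0} and $\Vol=\sum\vol_x+\cV$, and split each site's terms with the partition of unity. A core particle is confined to a cube of volume at most $1$, so $I_x\ge0$. Its share $\chi_{\rm core}$ therefore contributes at least $-C\beta\eps$. We set aside $\beta D$, $\beta P\cV$, and the barriers at rough atoms. To the rest we apply Lemma~\ref{one} in each chart. The deleted barriers cost at most $\sum_{j\ge0}N_j$, plus $1$ for each rough atom.

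\emph{Step 2: the terms $J_i$ nearly cancel.}
Put $\alpha_{ij}(x,z)=\chi_i(x)\chi_j(z)-\chi_j(x)\chi_i(z)$, where $j$ may also be ``core'' or ``out''. Then $\chi_i(x)-\chi_i(z)=\sum_j\alpha_{ij}(x,z)$.

The pair $(0,{\rm out})$ gives the second term of $\mathcal O$. Pairs $(i,{\rm core})$ occur only for $r_i\le Cr_*$. They contribute at most $r_*^C\sqrt\beta\,N_{-1}$, since there $\tilde S$ is of order $\sqrt\beta$.

Consider two overlapping charts, with radii comparable to $r$. At negligible cost we retain the same terms in both. Since $\alpha_{ji}=-\alpha_{ij}$ and $\E\tilde S=0$, the pair contributes
\begin{equation}\label{pair}
\sum_{x,z}\alpha_{ij}\,\E\big[(S^i-S^j)(x,z)\cdot(w^i-\E w^i)(z)\big]+\sum_{x,z}\alpha_{ij}\,\E\big[\tilde S^j(x,z)\cdot(u^j-u^i)(z)\big].
\end{equation}
At sites essential for both charts, $|\alpha_{ij}|\le CL|x-z|r^{-1}\chi_i\chi_j$. Also $Y^i-Y^j=w^j-w^i$. As in \eqref{T1}, the first sum is at most $r^{-\kappa/2}(\Gamma_i+\Gamma_j)+r^{2\kappa}$.

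For the second sum, let $\hat u^i$ be the reference field with the rotation of chart $i$ and the Brownian motions of chart $j$. Let $\hat S^j$ be the kernel with the rotation of chart $j$ and the motions of chart $i$.

The pair $(u^j,\hat u^i)$ is driven by one family of motions. Its law is therefore invariant under $\mathbb T$. It is also invariant under the point inversion, applied to both labels and displacements, because $-I$ commutes with all rotations. Hence $\E[\tilde S^j(x,x+b)\cdot(u^j-\hat u^i)(x+b)]$ depends only on $b$ and on the sublattice of $x$. Its sum over the two sublattices is even in $b$. Its absolute value, weighted by $|b|$, has sum at most $C$.

By Poisson summation, the sum of the smooth function $\alpha_{ij}(x,x+b)$ over either sublattice equals the same multiple of $\int\alpha_{ij}(x,x+b)\,dx$, up to $O(|b|)$. This integral is odd in $b$, since $\alpha_{ij}$ is antisymmetric in $(x,z)$. So the part of \eqref{pair} involving $u^j-\hat u^i$ is $O(1)$.

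The two families of motions agree on the overlap and are independent elsewhere, so they are exchangeable. Therefore
\[
\E\big[\tilde S^j\cdot(\hat u^i-u^i)\big]=\tfrac12\,\E\big[(S^j-\hat S^j)\cdot(\hat u^i-u^i)\big].
\]
Cover the support of $\alpha_{ij}$ by boundedly many smaller charts inside the overlap. Apply Lemma~\ref{local} to both factors, together with \eqref{lip} and \eqref{fluct}. This part of \eqref{pair} is then at most $CL(r^{2\kappa}+\beta\eps/r)$.

\emph{Step 3: adding the errors.}
The terms $r^{-\kappa/2}\Gamma$ are absorbed by $c\sum\Gamma_i$. What remains is at most $C(r^{3\kappa}+\beta\eps r^{-1/2})$ per chart, plus the errors from Step 1 and from the core. Use the bounds on the number of charts, \eqref{V}, and $R_j^{3\kappa}=p_j^{0.03}$. Since $\eps r_*^C\ll1.64^{-q}$, the sum is at most $V/100+CR^{3\kappa}\mathfrak t$.

\emph{Step 4: paying for the witness.}
The term $\beta D$ pays for the irregular atoms, and half of $\beta P\cV$ pays for the empty balls. The ball of a mark or of a rough atom lies in a chart where $\chi_i\ge c$.

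A mark of level $j$ requires $|A_j|>\frac12$. By \eqref{Aj} and the variance bound for $u^i$, its ball has $\beta\sum\E|Dw^i|^2\ge c\beta\tau_j^2\ell_{j-1}^3-C$. This is much larger than $p_j$.

For a rough atom of level $j$, the Poincar\'e inequality and Lemma~\ref{ref}(a),(b) give
\[
\theta p_j\le\E\mathcal R_j(x)\le C\beta\sum_{\rm ball}\E|Dw^i|^2+\beta\sum_{j'\le j}\E\bb_{j'}(x)+CR_j^\kappa .
\]
The balls are disjoint and $\theta$ is small. So half of $c\sum\Gamma_i$, together with the barriers set aside, pays for these atoms.
\end{proof}

\subsection{Proof of the Peierls estimate}

\begin{proof}[Proof of Proposition~\ref{peierls}]
Let $Z_s=\int W^s$, and let $\nu$ be the normalized weight, so that $\mathcal F(\nu)=-\log Z_s$. Write $Y=Y^0$, $w=w^0$, $\phi=\phi_0$ and $\Gamma=\Gamma_0$. The placement $\phi$ satisfies \eqref{shell}, up to a change of the constant. We build a refill by
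\[
\tilde y=(1-\chi)y+\chi Y\qquad(|z|<10R),
\]
where $\chi=1$ on the inner labels. This is again a driven field, and by convexity $I_x(\tilde y)\le(1-\chi)I_x(y)+\chi I_x(Y)$.

Let $\mathcal A$ be the event that, on the labels up to $15R$, all barriers of $Y$ are at most $R^{\kappa/100}$ and $|u^0|\le\rho$. By Lemma~\ref{ref}, its complement has probability at most $\exp(-R^{\kappa/200})$. On $\mathcal A$ we have $|w|\le C\rho$ in the shell.

At a site $x$ with $\chi(x)\ge\eps R^{-20}$, write
\[
\tilde y=(1-\chi(x))\,y+\chi(x)\,(Y+e_x),\qquad e_x=\frac{\chi(x)-\chi}{\chi(x)}\,w .
\]
On $\mathcal A$, the field $e_x$ changes the star and each $A_j(x)$ by at most $R^{-\kappa/2}$. This changes $1+\bb_j$ by a bounded factor only. The barriers are convex. The other terms have Hessian at least $-C\delta_*\beta$ on fields near the common placement $\phi$. Hence
\[
G_x(\tilde y)\le(1-\chi(x))G_x(y)+\chi(x)G_x(Y)+\sum_z(\chi(x)-\chi(z))\,S(x,z)\cdot w(z)+Q_x+Q'_x .
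\]
The terms $Q'_x$ come from the lack of convexity and sum in expectation to at most $C\delta_*\Gamma$. The term $Q_x$ is $\chi(x)$ times the quadratic Taylor remainder in $e_x$. At the other sites, $\tilde y-y$ is of order $R^{-19}$ and the barriers of $y$ are at most $p$, so the error is negligible. The same computations show that $\tilde y$ satisfies \eqref{fill} on $\mathcal A$.

Each term's contribution to $Q_x$ is at most a Hessian bound, times $|\nabla\chi|^2/\chi$, times a local mean square of $w$. The Hessian bounds depend only on $Y$. They sum to at most $C\beta L$ on $\mathcal A$, and to at most $C\beta$ in expectation, by Lemma~\ref{ref}(c). Decompose
\[
w=(\E\bar y-\phi)+\E(w-\bar w)+(w-\E w).
\]
The first part is deterministic, so for it we use the bound in expectation, $|\nabla\chi|^2/\chi\le CR^{-2}$, and \eqref{shell}. For the other two we use the bound on $\mathcal A$, with \eqref{chi}, the Poincar\'e inequality and \eqref{fluct}. This gives
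\[
\sum_x\E[Q_x;\mathcal A]\le C\theta p+R^{-\kappa}\Gamma+R^{2\kappa}.
\]
The mean of $S$ in the linear term is bounded as in \eqref{mean}. The terms $\E G_x(Y)+I_x(Y)$ are negligible.

We now remove the event $\mathcal A^c$. Gluing $y$ to $\phi$ instead of $Y$, and perturbing each particle by $R^{-10}$, shows that $Z^{\rm fill}\ge e^{-R^5}$. Skeletons with $Z_s\le e^{-R^{10}}$ may therefore be ignored. For the others, the drifts and all terms above have second moments at most $R^C$, with the origin placed in the cell.

Let $\tilde\nu$ be the law of $\tilde y$ given $\mathcal A$. For relative entropy with respect to the Gaussian law of $\xi(1)$, we have $\mathbb P(\mathcal A)\,H(\tilde\nu)\le H(\text{law of }\tilde y)+\log2$. Thus $-\Ent(\tilde\nu)\le\sum I_x(\tilde y)+2$. The Gibbs variational principle for $\tilde\nu$ gives
\[
-\log Z^{\rm fill}+\beta P\Vol\le\mathcal O+C\delta_*\Gamma+C\theta p+CR^{2\kappa}.
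\]
The constants here and in Proposition~\ref{comp} depend on neither $\delta_*$ nor $\theta$. Choose these parameters small enough that $C\delta_*\Gamma$ is absorbed and $C\theta\le1/200$. Since $V\ge p$, we obtain $Z_s\le e^{-0.98V}Z^{\rm fill}$. Summing over skeletons with Lemma~\ref{count} finishes the proof.
\end{proof}

\section{Proof of the main result}\label{s5}

\subsection{Bounding the observable}

Let $\mathbb P$ be a translation-invariant Gibbs measure. Let $R=R_K$, $P=P_K$ and $r=10^{-4}R$. Choose $\Omega$ to be a fundamental parallelepiped of $n\Lambda_K\mathbb T$, enlarged by $2\sqrt n$ on all sides.

\begin{lemma}[Bounding the observable]\label{obs}
As $K\to\infty$,
\[
\E\,\inf_{\cC}\ \mm_{B(0,r)}(\omega,\cC)\le\big(C/\beta+o(1)\big)\,r^3,
\]
where $\cC$ ranges over the isometric copies of $\Lambda_K\HH$.
\end{lemma}

\begin{proof}
We first bound $Z_\Omega=\int W_K$ from below. Take a reference field with $|u|\le\sqrt n$, an event of probability at least $\frac12$. Keep the particles labelled by a fundamental domain, and add no marks. The only defects then form one large cluster along the surface, so all $s_j$ equal $1$. Cutting changes the energy by at most $C\beta n^2$, and a configuration arises from boundedly many fields. Hence
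\begin{equation}\label{Zlow}
\log Z_\Omega\ge\beta P|\Omega|-C\beta n^{5/2}.
\end{equation}

Next, the law of $\omega\cap\Omega$ under $\mathbb P$ is at most $e^{C\beta n^2}P_\Omega$. Indeed, the interaction with the exterior is at least $-Cn^2$, and it is non-positive if a boundary layer of width $1$ is empty. Emptying that layer reduces the partition function by a factor of at most $e^{C\beta n^2}$.

Run the Markov chain of Section~\ref{s3} from this law. The domination persists. Let $\pi_s$ be the probability of the skeleton $s$ at level $K$, and let $\nu_s$ be the conditional law of $y$. Then
\[
\mathcal F(\nu_s)\le C\beta n^2-\log Z_\Omega-\log\pi_s .
\]
By Lemma~\ref{count}, $-\sum\pi_s\log\pi_s\le\E V/50+CR^{4\kappa}\mathfrak t$. Proposition~\ref{comp} and \eqref{Zlow} now give
\begin{equation}\label{final}
\E\Big[V+\sum_i\Gamma_i+\beta P\cV\Big]\le CR^{4\kappa-3}|\Omega| .
\end{equation}

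Let $o$ be uniform in $\Omega$. Since $V\ge R^\gamma N_K$, with probability $1-o(1)$ the point $o$ is covered by a polyhedron of $\omega_K$ and is farther than $3R$ from all irregular particles. The ball $B(o,r)$ then lies well inside the region where $\psi_i=1$, for some chart of radius $\lfloor R/100\rfloor$. We claim that
\[
\inf_{\cC}\mm_{B(o,r)}(\omega_K,\cC)\le C\sum_z\chi_i(z)\,|y(z)-\phi_i(z)|^2 .
\]
If $|y-\phi_i|\le r$ at the particle nearest to $o$, take $\cC=\phi_i(\HH)$. Otherwise the right side is at least of order $r^3$, since $y-\phi_i$ is Lipschitz. This proves the claim.

Given the skeleton, the right side has expectation at most $C(R^2\Gamma_i+R^3)/\beta$, by Lemma~\ref{ref}(b). Averaging over $o$ and using \eqref{final} gives the asserted bound for $\omega_K$.

Finally, $\omega_0$ and $\omega_K$ differ in at most $C\sum_{k<K}R_k^3\mathsf n_k$ particles. By Lemma~\ref{step}, the domination and Jensen's inequality, $\E\mathsf n_k\le e^{-p_k/2}|\Omega|+C\beta n^2$. So the expected density of differences is at most $1/\beta+o(1)$. Each difference changes $\mm$ by at most $C$. Translation invariance of $\mathbb P$ lets us replace $o$ by $0$.
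\end{proof}

\subsection{Identifying long-range order}

\begin{proof}[Proof of Theorem~\ref{thm}]
Pass to a subsequence along which $\Lambda_K\to\Lambda$; it does not depend on $\mathbb P$. The copies of $\Lambda_K\HH$ form a compact homogeneous space. Given $\omega$, sample a copy $\cC$ with density proportional to $\exp(-\mm_{B(0,r)}(\omega,\cC)/r)$ with respect to the invariant measure.

Moving $\cC$ by an isometry within $r^{-2}$ of the identity changes $\mm_{B(0,r)}$ by $O(r^2)$. The copies obtained in this way have measure at least $r^{-C}$. So the expected mismatch exceeds the infimum by $O(r^2)$ only.

A change of $\omega$ in a fixed bounded set changes the sampling density by a factor $e^{O(1/r)}$. Hence, given $\cC$, the DLR equations in that set hold up to such a factor.

Now translate $(\omega,\cC)$ by a uniform point of $B(0,r)$, and take a subsequential limit as $K\to\infty$. The limit is translation invariant, which is (i). It satisfies (iii) by Lemma~\ref{obs}. The law of $\omega$ is $\mathbb P$ for every $K$, so expectations of $g(\omega)g'(\cC)$ converge for bounded measurable $g$ and continuous $g'$. The DLR equations given $\cC$ therefore hold exactly in the limit.

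The translation lattice of $\cC$ is unchanged by translations. Conditionally on this lattice, the law of $(\omega,\cC)$ is still translation invariant, and the lattice fixes $\cC$. This gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Apply Theorem~\ref{thm} to any translation-invariant Gibbs measure. Map $\cC$ onto $\Lambda\HH$ by an isometry, and average over the finite group $\mathbb G/\mathbb T$. By (ii), the resulting law of $\omega$ is a Gibbs measure with all symmetries of $\Lambda\HH$. The mismatch bound follows from (iii).

Each site thus has a particle within $1/100$ with probability close to $1$. Each point at distance $1/4$ from $\Lambda\HH$ has one with probability close to $0$. A non-trivial one-parameter group of isometries moves some site to such a point, so it cannot preserve the measure. The symmetry group is closed, hence discrete.
\end{proof}

\appendix
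\section{Appendix}

\subsection{Entropy and drifts}\label{afoll}

Let $(\xi_x)$ be finitely many independent Brownian motions in $\R^3$, of variance $t/\beta$, in some filtration $(\mathcal F_t)$. A \emph{driven field} is $y(x)=\xi_x(1)+\int_0^1\mathsf a_x(t)\,dt$, with $\mathsf a$ adapted and square integrable. Put
\[
I_x(y)=\frac\beta2\,\E\Big[\int_0^1|\mathsf a_x(t)|^2dt-|y(x)|^2\Big]-\frac32\log\frac{2\pi}\beta .
\]

\begin{fact}[F\"ollmer \cite{Fo}; Lehec {\cite[Section 2]{Lehec}}]
Every driven field satisfies $-\Ent(y)\le\sum_xI_x(y)$. Every law with finite entropy and finite second moment is the law of a driven field for which equality holds. For a $C^1$ density $e^{-\cH}$ with square-integrable $\nabla\cH$, this optimal field $Y$ has drift $\mathsf a(t)=\E[Y-\beta^{-1}\nabla\cH(Y)\mid\mathcal F_t]$.
\end{fact}

The optimal drift is a function of time and of the current position, and it is smooth for $t<1$. By pathwise uniqueness, $Y$ is a function of $\xi$. This function commutes with the orthogonal symmetries of the law. The formula for the drift remains valid in any larger filtration in which $\xi$ is a Brownian motion.

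The functional $I_x$ is unchanged when a constant is added to $y(x)$. It is convex in $\mathsf a_x$, since its quadratic part is $\frac\beta2\E[\int|\mathsf a_x|^2-|\int\mathsf a_x|^2]\ge0$. Computing its derivative at the optimal drift gives, for each $x$ and each driven field $y$,
\begin{equation}\label{subgrad}
I_x(y)\ge I_x(Y)-\E\big[\partial_x\cH(Y)\cdot(y(x)-Y(x))\big].
\end{equation}
The Fact applied to a single particle shows that $I_x(y)\ge0$ if $y(x)$ is confined to a set of volume at most $1$.

\subsection{Rigidity}

The theorem of Friesecke, James and M\"uller \cite{FJM} states the following. On a bounded Lipschitz domain, every $H^1$ map $g$ admits a rotation $O$ with $\|\nabla g-O\|_2\le C\|\dist(\nabla g,SO(3))\|_2$, and the constant is invariant under scaling. By piecewise affine interpolation, it holds for the stars of a field on a ball or a thick shell in $\HH$.

\begin{lemma}[Weighted rigidity]\label{rigid}
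In a chart of radius $r$, let $Y=\phi+u$ with $|Du|\le\tau$. Let $y$ be a field of regular particles with the orientation of $\phi$, and put $w=y-Y$. Then
\[
\sum\chi\big(|Dw|^2+r^{-2}|w|^2\big)\le C\sum\chi\,\dist(Dy,SO(3)DY)^2+Cr^{-2}\Big(\exc(\phi)+\sum_{\rm inner}|\bar u|^2\Big).
\]
\end{lemma}

\begin{proof}
The weight $\chi$ is comparable to the bump function $\psi$ of the chart. The level sets of $\psi$ are balls or thick shells containing a neighbourhood of the inner part. So it suffices to prove the unweighted inequality on such a set $X$, and then to integrate over the levels.

At each site write $Dy=O\,DY+e$, with $O\in SO(3)$ and $|e|$ minimal. Then $|O-I|\le C|Dw|$ and $D(y-u)=O\,D\phi+(O-I)Du+e$. Rigidity and the Poincar\'e inequality give a placement $\phi'$ with
\[
\sum_X\big(|D(y-u-\phi')|^2+r^{-2}|y-u-\phi'|^2\big)\le C\Delta,\qquad\Delta=\sum_X\big(|e|^2+\tau^2|Dw|^2\big).
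\]
Hence $\sum_{\rm inner}|\bar y-\phi'|^2\le C\big(r^2\Delta+\sum_{\rm inner}|\bar u|^2\big)$. The same bound holds for $\phi$, with $\exc(\phi)$ added. This controls the affine map $\phi'-\phi$ on all of $X$. Since $w=(y-u-\phi')+(\phi'-\phi)$, the claim follows after absorbing the term $\tau^2|Dw|^2$.
\end{proof}

\subsection{Counting skeletons}\label{acount}

\begin{proof}[Proof of Lemma~\ref{count}]
We bound the logarithm of the number of choices. A set with at most $\ell^Ca$ elements has at most $\ell^{Cb}e^a$ subsets of size $b$.

Specify the rounded positions of maximal $R_j$-separated sets of irregular particles, for $j=k,\dots,0$. Each set has at most $CN_j$ points and lies within $R_{j+1}$ of the previous one. The first is located relative to the cell, or to a grid of mesh $R$ in the box. Next specify the irregular particles, the core particles and the centres. This costs at most
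\[
C\sum_{j\ge0}N_j\log R_j+(r_*^C+C\log R_0)N_{-1}+C\mathfrak t,
\]
plus $C\log r_i$ per chart. The other data of chart $i$ cost at most $Cr_i^{3\kappa}\log(\beta r_i)$.

Given (S1), consider an index $x$ and a length $\ell\le R_{k+1}$. We claim that at most $C\ell^3$ indices can lie within $\ell\ge r_*$ of $x$ in some state with these data. The data determine $d(x)$ up to a constant factor, and the position of $x$ up to $Cd(x)$. If $d(x)\ge C\ell$, all the indices in question have labels within $2\ell$ of $x$ in one chart. Otherwise they lie within $C\ell$ of $x$ in every such state, and the hard core bounds their number.

The claim shows that all but $CR_j^3N_j$ barriers of level $j$ are secured. It also lets us specify the sets in (S3) from the top level down, and then the atoms. Each point or atom of level $j$ costs $C\log R_j$, up to an additional $C\sum_jN_j$ in total. An atom of level $j$ has value at least $\theta^2p_j$. By \eqref{V} and the bounds on the number of charts, the total cost, including the choice of the cardinalities, is at most $t/100+CR^{4\kappa}\mathfrak t$.
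\end{proof}

\end{document}
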